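\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bfC}{{\mathbf C}}
\newcommand{\bfF}{{\mathbf F}}
\newcommand{\bfP}{{\mathbf P}}
\newcommand{\bfQ}{{\mathbf Q}}
\newcommand{\bfR}{{\mathbf R}}
\newcommand{\bfZ}{{\mathbf Z}}
\newcommand{\Qp}{\overline{\mathbf Q}_p}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\dA}{{\mathcal A}}
\newcommand{\dC}{{\mathcal C}}
\newcommand{\dE}{{\mathcal E}}
\newcommand{\dF}{{\mathcal F}}
\newcommand{\dH}{{\mathcal H}}
\newcommand{\dM}{{\mathcal M}}
\newcommand{\dO}{{\mathcal O}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\an}{{\rm an}}
\newcommand{\et}{{\text{\rm \'et}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\PGL}{PGL}
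\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\title{Non-archimedean rigidity of quaternionic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to $p$-adic uniformization by quaternionic lattices. Let $X$ be a smooth projective variety over $\Qp$, of any dimension and with any reduction. We show that a Zariski-dense representation of the fundamental group of its Berkovich space in $\PGL_2(\bfC)$ comes, on a finite cover, either from a curve or from an arithmetic quotient of a product of Drinfeld upper half planes. This is a non-archimedean analogue of the theorem of Corlette and Simpson. We deduce analogues of the strong rigidity theorems of Siu, Jost--Yau and Mok, and a characterization of the $p$-adically uniformized irreducible fake quadrics.
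\end{abstract}

\maketitle

\section{Introduction}

The Berkovich space of a $p$-adic variety has an ordinary topological fundamental group. For a curve this group is free. In higher dimension, arithmetic groups appear through non-archimedean uniformization. We show that these two sources account for all Zariski-dense representations of rank two.

Throughout, a \emph{variety} is a smooth, connected, projective scheme $X$ over $\Qp$. We write $X^\an$ for its Berkovich space over $\bfC_p$, and $\Pi(X)$ and $\wt X$ for the fundamental group and the universal cover of $X^\an$. If $X$ has strictly semistable reduction, then $\Pi(X)$ is the fundamental group of the dual complex of the special fiber.

Mumford used a lattice in $\PGL_3(\bfQ_2)$ to construct the first fake projective plane \cite{Mum79}. Stix and Vdovina adapted his method to products of trees and obtained a fake quadric in positive characteristic \cite{SV17}. Mendel and Vdovina recently found the first $p$-adically uniformized fake quadrics in characteristic zero \cite{MV26}. We recall their setting.

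Let $B$ be a totally definite quaternion algebra over a totally real field $K$. Let $\fs\subseteq\fo_K$ be a square-free ideal coprime to the discriminant of $B$, with $r=\omega(\fs)$ prime factors. The $\fs$-arithmetic subgroups of $B^\times/K^\times$ form a commensurability class $\dC^*(B,\fs)$ of cocompact lattices in $\prod_{\fp\mid\fs}\PGL_2(K_\fp)$. They act on the product $T_\fs$ of the Bruhat--Tits trees. By Margulis' arithmeticity theorem, every irreducible lattice in a product of two or more such groups is of this form. As in \cite{MV26}, the ideal $\fs$ is \emph{eligible} over $p$ if all of its prime factors lie over $p$. In that case, a choice of embeddings $i_\fp:K_\fp\to\Qp$ defines a product of Drinfeld upper half planes
\[
\Omega_\fs=\prod_{\fp\mid\fs}\Bigl((\bfP^1_{\bfC_p})^\an\smallsetminus\bfP^1(i_\fp K_\fp)\Bigr).
\]

\begin{prop}[{\cite{Var98}; see \cite[Proposition 1]{MV26}}]\label{prop:unif}
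If $\fs$ is eligible over $p$ and $\Gamma\in\dC^*(B,\fs)$ is torsion-free, then $\Gamma\backslash\Omega_\fs$ is the Berkovich space of a variety $Y_\Gamma$. Its canonical class is ample, and $K_{Y_\Gamma}^r=2^r\,r!\,|\chi(\Gamma)|$.
\end{prop}

Since $\Omega_\fs$ retracts onto $T_\fs$, we have $\Pi(Y_\Gamma)=\Gamma$. This construction passes from a group to a variety, and our results go in the other direction. Call a representation $\rho$ of $\Pi(X)$ \emph{fibered} if there are a finite topological cover $X_1\to X$ and a morphism from $X_1$ to a curve $C$ such that $\rho|_{\Pi(X_1)}$ factors through the free group $\Pi(C)$.

\begin{thmABC}\label{thm:A}
Let $X$ be a variety, and let $\rho:\Pi(X)\to\PGL_2(\bfC)$ be Zariski dense and not fibered. Then there are a totally real field $K\subseteq\bfC$, a totally definite quaternion algebra $B/K$, an ideal $\fs$ eligible over $p$ with $\omega(\fs)\geq2$, and embeddings $i_\fp$, with the following properties.
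\begin{enumerate}
\item After conjugation, $\rho$ takes values in a lattice $\Gamma\in\dC^*(B,\fs)$, and it is unbounded at every $\fp\mid\fs$.
\item There is a $\rho$-equivariant analytic map $\wt X\to\Omega_\fs$.
\end{enumerate}
In particular, on a finite topological cover of $X$, the representation $\rho$ is induced by a morphism to one of the varieties of Proposition \ref{prop:unif}.
\end{thmABC}

No assumption is made on the dimension or the reduction of $X$, or on the coefficients of $\rho$. The first consequence is a superrigidity theorem for the varieties $Y_\Gamma$.

\begin{thmABC}\label{thm:B}
Let $\Gamma\in\dC^*(B,\fs)$ be torsion-free, where $\omega(\fs)\geq2$ and $\fs$ is not assumed to be eligible. Let $X$ be a variety and let $h:\Pi(X)\to\Gamma$ have image of finite index. Suppose that $h$ is injective or, more generally, that $h$ does not factor through a free group on any subgroup of finite index. Then $\fs$ is eligible over $p$, and for a suitable choice of the $i_\fp$, the map $h$ is induced by a morphism $X\to Y_\Gamma$.
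\end{thmABC}

For example, the three torsion-free lattices of Euler characteristic one in \cite[Theorem C]{MV26} are not of the form $\Pi(X)$ for any $p$. The second consequence is strong rigidity.

\begin{thmABC}\label{thm:C}
Let $\Gamma$ be as in Theorem \ref{thm:B}, and let $X$ be a variety of dimension $r=\omega(\fs)$ with nef canonical class. Suppose that $X^\an$ is homotopy equivalent to $\Gamma\backslash T_\fs$. If $r=2$, it is enough that $\Pi(X)\cong\Gamma$. Then
\[
K_X^r\geq 2^r\,r!\,|\chi(\Gamma)|,
\]
with equality if and only if $X\cong Y_\Gamma$ for some choice of the $i_\fp$.
\end{thmABC}

A fake quadric is a minimal surface of general type with $K^2=8$ and $p_g=q=0$. Applying Theorem \ref{thm:C} to an \'etale cover gives the following.

\begin{cor}
Let $X$ be a fake quadric over $\Qp$. Suppose that an \'etale cover $X'\to X$ of degree $m$ has $\Pi(X')\cong\Gamma$, with $\Gamma$ as above and $r=2$. Then $\chi(\Gamma)\leq m$, and equality holds if and only if $X'\cong Y_\Gamma$.
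\end{cor}

The surfaces of \cite[Theorem A]{MV26} attain equality.

These results have well-known models over $\bfC$. Corlette and Simpson proved that a Zariski-dense rank two representation of the fundamental group of a projective manifold comes from an orbicurve or from a Shimura stack covered by a polydisk \cite{CS08}. Strong rigidity goes back to Siu \cite{Siu80}, and for polydisk quotients it is due to Jost--Yau and Mok \cite{JY85,Mok85}. On the non-archimedean side, the closest work that we know is that of Cartwright. He proved a Hodge index theorem for two-dimensional tropical complexes, and showed that a hyperbolic surface is not the dual complex of a semistable degeneration of surfaces \cite{Car15a,Car15b}.

The complex theorems do not apply directly, because $\Pi(X)$ need not be a quotient of the complex fundamental group. It is not one for $X=Y_\Gamma$, by Margulis' normal subgroup theorem. We therefore pass through an $\ell$-adic completion. The theorem of Corlette and Simpson then gives an abelian scheme whose reduction is constant up to isogeny, and we study it with the period maps of Drinfeld and Rapoport--Zink \cite{Dri76,RZ96}. A similar passage from trivial $\ell$-adic monodromy to a Rapoport--Zink space appears in \cite{OSZP23}.

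This only places the reduction of $X$ in the basic locus of a Shimura variety, and most Shimura varieties have no $p$-adic uniformization. The main point is to show that there is at most one period coordinate for each prime of $K$ above $p$. We deduce this from Proposition \ref{prop:key}, which says that the action of $\Pi(X)$ on a Bruhat--Tits tree determines the numerical class of every period coordinate at that prime, up to a scalar. Its proof carries the Bochner argument of Gromov and Schoen \cite{GS92} over to the dual complex, using discrete harmonic maps as in \cite{IN05}.

Our method needs a linear representation of rank two in characteristic zero. It does not decide whether a non-linear lattice in a product of trees can be of the form $\Pi(X)$. We also do not claim that the image of $\rho$ in Theorem \ref{thm:A} has finite index in $\Gamma$.

Section \ref{sec:berk} contains background on $\Pi(X)$ and on flat $\bfP^1$-bundles. In Section \ref{sec:trees}, we prove Proposition \ref{prop:key}. Section \ref{sec:abelian} constructs the quaternion algebra $B$ and the period maps. In Section \ref{sec:rigidity}, we show that the period maps take values in $\Omega_\fs$, and we prove Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.

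\begin{nota}
We use the following conventions.
\begin{itemize}
\item We fix an isomorphism $\Qp\cong\bfC$, and $X(\bfC)$ is the resulting complex manifold.
\item An \emph{alteration} is a surjective, generically finite morphism of varieties.
\item Sections and morphisms obtained from analytic maps are taken over $\bfC_p$. They are algebraic by GAGA.
\item $\chi(\Gamma)$ is the Euler characteristic of $\Gamma$.
\end{itemize}
\end{nota}

\section{Berkovich fundamental groups}\label{sec:berk}

In this section, we collect the facts about $\Pi(X)$ that we need, and we give a criterion for a representation to be fibered.

\subsection{Covers and semistable models}\label{sec:models}

The space $X^\an$ is compact, connected and locally contractible \cite{Ber99}. Its finite topological covers are finite \'etale, so $\pi_1^\et(X)$ surjects onto the profinite completion of $\Pi(X)$ \cite[Section 2]{dJ95}.

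\begin{lem}\label{lem:alteration}
If $X'\to X$ is an alteration, then the image of $\Pi(X')$ has finite index in $\Pi(X)$.
\end{lem}

\begin{proof}
Let $V\subseteq X$ be a dense open set over which $X'$ is finite \'etale of degree $m$. Its preimage $\wt V\subseteq\wt X$ is connected, since $\wt X$ is smooth and connected \cite[Section 3.3]{Ber90}. Hence $X'\times_X\wt V$ has at most $m$ components. It is dense in $X'\times_X\wt X$, whose components correspond to the cosets of the image.
\end{proof}

A \emph{semistable model} of $X$ is a regular, flat, projective scheme $\fX$ over $\fo_L$, for a finite extension $L/\bfQ_p$, with geometric generic fiber $X$. We require that the special fiber $X_0$ is a reduced divisor with strict normal crossings, and that its strata are geometrically connected. By \cite[Theorem 6.5]{dJ96}, every variety has an alteration with a semistable model. This model can be taken to dominate a given model, and $L$ can be taken to contain a given field.

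Let $\Delta$ be the dual complex of $X_0$. Then $X^\an$ deformation retracts onto $\Delta$, and so does the Berkovich space over $L$ \cite{Ber99}. Thus $\Pi(X)=\pi_1(\Delta)$. By Lemma \ref{lem:alteration}, it follows that $\Pi(X)$ is finitely generated for every variety. A cover of $\Delta$ defines a cover of the formal completion of $\fX$ that is trivial over each component of $X_0$, and its generic fiber is the corresponding topological cover. For the universal cover $\wt\Delta$, we denote this formal scheme by $\wt\fX$ and its special fiber by $\wt X_0$.

\subsection{Positive sections}

A representation $\rho:\Pi(X)\to\PGL_2(\Qp)$ defines a $\bfP^1$-bundle
\[
P=\Pi(X)\backslash(\wt X\times\bfP^1)
\]
on $X$. Its sections correspond to the $\rho$-equivariant analytic maps $\wt X\to\bfP^1$. For a section $s$, set $\omega_s=s^*\Omega^1_{P/X}$. We call $s$ \emph{positive} if $\omega_s$ is nef and not numerically trivial. This property is preserved and reflected by pullback along alterations. If $\rho$ lifts to $\SL_2(\Qp)$, then $s$ is a line subbundle $M$ of the associated rank two bundle, and $\omega_s=M^{\otimes2}$.

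\begin{lem}\label{lem:positive}
The bundle $P$ has at most one positive section. Moreover, let $X'\to X$ be an alteration that factors through a finite cover $X_1\to X$, and let $s'$ be a positive section of $P$ over $X'$. If $\omega_{s'}$ is pulled back from $X_1$, then $s'$ is the pullback of a positive section over $X$.
\end{lem}

\begin{proof}
The expression $(z_1-z_2)^2/(dz_1\,dz_2)$ on $\bfP^1\times\bfP^1$ is $\PGL_2$-invariant. Hence two distinct sections $s_1,s_2$ give a non-zero section of $\omega_{s_1}^{-1}\otimes\omega_{s_2}^{-1}$, and they cannot both be positive.

Let $Z\subseteq P$ be the image of $s'$. Apply uniqueness on a resolution of each component of $X'\times_XX'$ that dominates $X$. This shows that $Z\to X$ is birational. On a connected component of a fiber of $X'\to X$, the section $s'$ is a map to $\bfP^1$ under which $\Omega^1_{\bfP^1}$ pulls back to a trivial bundle, so it is constant. Thus $Z\to X$ is also finite, and it is an isomorphism.
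\end{proof}

\subsection{Fibered representations}

Let $\ell\neq p$ be an odd prime, and let
\[
U=\ker\bigl(\SL_2(\bfZ_\ell)\to\SL_2(\bfF_\ell)\bigr).
\]
This group is torsion-free and embeds in $\PGL_2(\bfQ_\ell)$. A representation $\rho:\Pi(X)\to U$ extends to the profinite completion. It therefore defines a representation $\rho^\et$ of $\pi_1^\et(X)$, and by restriction a representation $\rho^\bfC$ of $\pi_1(X(\bfC))$. The three images have the same closure in $U$.

\begin{lem}\label{lem:fibered}
Let $\rho:\Pi(X)\to U$ be Zariski dense. Let $X^\sharp\to X$ be a birational morphism of varieties, and let $X^\sharp\to C$ be a morphism onto a curve with connected fibers. If $\rho^\bfC$ is trivial on the fundamental group of a general fiber, then $\rho$ is fibered.
\end{lem}

\begin{proof}
The representation $\rho^\bfC$ factors through the orbifold fundamental group of $C$. Since $U$ is torsion-free, it factors through $\pi_1(C(\bfC))$. Thus $C$ has genus at least two, and the map descends to a morphism $g:X\to C$. We get a representation $\theta:\pi_1^\et(C)\to U$ with $\rho^\et=\theta\circ g_*$.

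Let $c\in C^\an$, and choose $x\in X^\an$ over $c$ whose completed residue field $\dH(x)$ is finite over $\dH(c)$. The finite covers defined by $\rho^\et$ are topological, so $\theta$ is trivial on the absolute Galois group of $\dH(x)$. Hence $\theta$ has finite, and so trivial, image on that of $\dH(c)$. The finite covers of $C$ defined by $\theta$ are therefore split at every point of $C^\an$. They are local isomorphisms by \cite[Theorem 3.4.1]{Ber93}, so they are topological covers. It follows that $\theta$ factors through the profinite completion of $\Pi(C)$, and that $\rho$ factors through $\Pi(C)$.
\end{proof}

We will also use Cassels' theorem that a finitely generated domain of characteristic zero embeds in $\bfZ_\ell$ for infinitely many $\ell$ \cite{Cas76}.

\section{Harmonic maps to Bruhat--Tits trees}\label{sec:trees}

In this section, we prove the following proposition. It does not involve arithmetic groups or Hodge theory.

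\begin{prop}\label{prop:key}
Let $X$ be a variety of dimension $n\geq2$ with an ample class $H$. Let $F/\bfQ_p$ be finite, and let $\rho:\Pi(X)\to\SL_2(F)$ be Zariski dense. Let $\sigma,\sigma':F\to\Qp$ be $\bfQ_p$-embeddings, not necessarily distinct. Suppose that the $\bfP^1$-bundles of $\sigma\circ\rho$ and $\sigma'\circ\rho$ have positive sections $s$ and $s'$. Then $\rho$ is unbounded, and
\[
\omega_s\cdot\omega_{s'}\cdot H^{n-2}=0.
\]
\end{prop}

We first reduce to a surface. Let $S\subseteq X$ be a general complete intersection surface for a multiple of $H$. By the Lefschetz theorem, the image of $\Pi(S)$ is dense in the profinite completion of $\Pi(X)$. After embedding the coefficients of $\rho$ in some $\bfZ_\ell$, we see that $\rho$ remains Zariski dense on $\Pi(S)$. The sections remain positive on $S$. By Lemma \ref{lem:alteration}, we may also pass to an alteration.

So assume that $X$ is a surface with a semistable model $\fX/\fo_L$, where $L$ contains $\sigma(F)$ and $\sigma'(F)$. The sections $s$ and $s'$ are Galois invariant by Lemma \ref{lem:positive}, so they are defined over $L$. Let $M$ and $M'$ be the corresponding line subbundles, and extend them to line bundles $\dM$ and $\dM'$ on $\fX$.

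\subsection{Balanced classes}

A vertex $i$ of $\Delta$ or $\wt\Delta$ corresponds to a smooth projective surface $Y_i$, an edge $e$ to a double curve $C_e$, and a triangle to a triple point. Fix an ample line bundle $\dH$ on $\fX$, and set $w_e=\dH\cdot C_e>0$.

A \emph{balanced class} is a family $\alpha=(\alpha_i)$ of real numerical divisor classes on the components $Y_i$ of $X_0$, such that $\alpha_i\cdot C_e=\alpha_j\cdot C_e$ whenever $e$ joins $i$ and $j$. We set $\alpha\cdot\beta=\sum_i\alpha_i\cdot\beta_i$. A line bundle on $\fX$ defines a balanced class, and for two line bundles this pairing is the intersection number on $X$. The next lemma is a form of the Hodge index theorem; compare \cite[Theorem 1.1]{Car15a}.

\begin{lem}\label{lem:index}
Let $\alpha,\beta$ be balanced classes with $\alpha^2,\beta^2\geq0$ and $\alpha\cdot\dH,\ \beta\cdot\dH>0$. If $\alpha\cdot\beta\leq0$, then $\alpha-c\beta$ lies in the radical of the pairing for some $c>0$.
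\end{lem}

\begin{proof}
We first show that the pairing is negative semidefinite on $\dH^\perp$. The divisor $\sum_jc_jY_j$ restricts to $\sum_e(c_j-c_i)C_e$ on $Y_i$, where $e$ runs over the edges from $i$ to its neighbors $j$. By the balancing condition, its class lies in the radical. Let $\gamma\cdot\dH=0$. Since $\Delta$ is connected, the Laplace equations
\[
\sum_ew_e(c_j-c_i)=-\gamma_i\cdot\dH
\]
have a solution. After adding $\sum_jc_jY_j$ to $\gamma$, we have $\gamma_i\cdot\dH=0$ for all $i$. Then $\gamma^2\leq0$ by the Hodge index theorem on each $Y_i$.

Now choose $c$ so that $\gamma=\alpha-c\beta$ lies in $\dH^\perp$. The hypotheses give $\gamma^2\geq0$. Hence $\gamma$ is orthogonal to $\dH^\perp$, as well as to $\dH$.
\end{proof}

\subsection{The class of a harmonic map}

Let $v$ be the valuation of $\Qp$ with $v(L^\times)=\bfZ$. Its restriction to $F$ does not depend on the embedding. Let $W$ be the space of linear forms on $F^2$. A basis $\xi_1,\xi_2$ of $W$ of determinant one and a real number $t$ define a valuation
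\[
\nu(x\xi_1+y\xi_2)=\min\bigl(v(x)+t,\ v(y)-t\bigr)
\]
on $W$. These valuations are the points of the Bruhat--Tits tree $T$ of $\SL_2(F)$. Each basis gives an apartment, which we metrize by the parameter $t$. We write $\nu_u$ for the valuation of a point $u\in T$.

For a $\rho$-equivariant map $i\mapsto u_i$ from the vertices of $\wt\Delta$ to $T$, let $d_e=d(u_i,u_j)$, where $e$ joins $i$ and $j$. Define the energy
\[
E(u)=\sum_{e\in\Delta}w_ed_e^2.
\]
The tree is locally finite and $\rho$ fixes no end. Hence the points moved a bounded distance by a finite generating set form a compact set, and $E$ attains its minimum. Fix a minimizer $u$.

A \emph{direction} at $u_i$ is a component $b$ of $T\smallsetminus\{u_i\}$. Define an effective real divisor on $Y_i$ by
\[
Z_i^b=\sum d_eC_e,
\]
where the sum is over the edges $e$ from $i$ to a vertex $j$ with $u_j\in b$. We call $b$ \emph{occupied} if $Z_i^b\neq0$, and we call $i$ \emph{branched} if at least three directions at $u_i$ are occupied. Set $h_b=\dH\cdot Z_i^b$. Moving $u_i$ and its translates slightly into the direction $b$ cannot decrease the energy, so
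\begin{equation}\label{eq:polygon}
h_b\leq\sum_{c\neq b}h_c.
\end{equation}
Let $\eta_i=\sum_bZ_i^b$ if $i$ is branched, and let $\eta_i=0$ otherwise.

\begin{lem}\label{lem:bochner}
If $i$ is branched, then the non-zero divisors $Z_i^b$ are nef, have square zero, and are numerically proportional. The family $\eta=(\eta_i)$ is a balanced class.
\end{lem}

\begin{proof}
For each vertex $i$, set
\[
Q_i=\sum_b(Z_i^b)^2-\sum_{b\neq c}Z_i^b\cdot Z_i^c,
\]
where the second sum is over ordered pairs. We claim that $\sum_{i\in\Delta}Q_i\geq0$. By the triple point formula, the self-intersections of $C_e$ on its two components add up to minus the number of triangles containing $e$. So $\sum_iQ_i$ is a sum over the triangles of $\Delta$. A triangle whose edges have lengths $d_1,d_2,d_3$ in $T$ contributes
\[
2\epsilon_{12}d_1d_2+2\epsilon_{13}d_1d_3+2\epsilon_{23}d_2d_3-d_1^2-d_2^2-d_3^2.
\]
Here $\epsilon_{12}=1$ if the first two edges leave their common vertex in the same direction, and $\epsilon_{12}=-1$ otherwise. In the first case $d_3\geq|d_1-d_2|$, and in the second $d_3=d_1+d_2$. Thus $2\epsilon_{12}d_1d_2\geq d_1^2+d_2^2-d_3^2$. Adding the three such inequalities proves the claim.

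Next, fix $i$ and drop it from the notation. By \eqref{eq:polygon}, there are unit vectors $n_b\in\bfR^2$ with $\sum_bh_bn_b=0$. Both coordinates of $\Theta=\sum_bn_b\otimes Z^b$ are orthogonal to $\dH$. The Hodge index theorem gives
\[
0\geq\Theta^2=Q_i+\sum_{b\neq c}\bigl(1+\langle n_b,n_c\rangle\bigr)Z^b\cdot Z^c.
\]
Each $Z^b\cdot Z^c$ with $b\neq c$ is non-negative, so $Q_i\leq0$. By the claim, all these inequalities are equalities. Hence $\Theta$ is numerically trivial, and $Z^b\cdot Z^c=0$ unless $n_c=-n_b$ or $c=b$.

Let $C$ be a component of $Z^b$. The equation $\Theta\cdot C=0$ now reads
\begin{equation}\label{eq:nef}
Z^b\cdot C=\sum_{c\neq b}Z^c\cdot C.
\end{equation}
So every $Z^b$ is nef. Suppose that $i$ is branched. Three unit vectors cannot be pairwise opposite, so $Z^b\cdot Z^c=0$ for two distinct occupied directions $b,c$. By the Hodge index theorem, two non-zero orthogonal nef classes are proportional and have square zero. Thus $Z^b\cdot C=0$ for each component $C$ of $Z^b$. By \eqref{eq:nef}, $Z^b$ is orthogonal to every $Z^{c'}$. The first assertion follows.

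Finally, let $e$ join $i$ and $j$. Suppose that $u_i\neq u_j$. If $i$ is branched, then $C_e$ is a component of $\eta_i$, so $\eta_i\cdot C_e=0$. This is also true if $i$ is not branched, and the same holds for $j$. Now suppose that $u_i=u_j$. Then $Z_i^b\cdot C_e=Z_j^b\cdot C_e$ for every $b$. Indeed, both equal $\sum d(u_i,u_k)$, summed over the triangles on $e$ whose third vertex $k$ has $u_k\in b$. If $\eta_i\cdot C_e>0$, then by proportionality $Z_i^b\cdot C_e>0$ for at least three $b$. So $j$ is branched, and $\eta_j\cdot C_e=\eta_i\cdot C_e$. By symmetry, $\eta$ is balanced.
\end{proof}

\subsection{Line subbundles}

We now compare $\eta$ with $\dM$. The idea is to use $u$ as a metric on the flat bundle.

\begin{lem}\label{lem:degree}
We have $\eta\cdot\dM\leq0$. If no vertex is branched, then $\dH\cdot\dM\leq0$.
\end{lem}

\begin{proof}
The pullback of $M$ to $\wt X$ is a subbundle of $F^2\otimes_\sigma\dO$. So each non-zero $\xi\in W$ defines a section of $M^{-1}$ on the generic fiber of $\wt\fX$. This section is not zero, since $\rho$ preserves no line.

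Let $e$ be an edge of $\wt\Delta$ from $i$ to $j$, and identify $e$ with $[0,1]$. A point $x\in e$ is the monomial valuation at the generic point of $C_e$ that gives weights $1-x$ and $x$ to the equations of $Y_i$ and $Y_j$. Let $a_x(\xi)$ be its value on the section $\xi$, computed in a local trivialization of $\dM^{-1}$. The function $x\mapsto a_x(\xi)$ is a minimum of finitely many affine functions. Write $\partial_e$ for the slope at $i$ along $e$. Divide $\xi$ by the $a_i(\xi)$-th power of a uniformizer of $L$, and restrict it to $Y_i$. The result is a non-zero rational section of $\dM^{-1}|_{Y_i}$ that is regular away from the double curves and has order $\partial_ea(\xi)$ along $C_e$. Hence, for every nef class $\alpha_i$ on $Y_i$,
\begin{equation}\label{eq:slopes}
-\alpha_i\cdot\dM\geq\sum_{e\ni i}(\alpha_i\cdot C_e)\,\partial_ea(\xi).
\end{equation}

Extend $u$ to the edges of $\wt\Delta$ by geodesics of constant speed, and set
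\[
m(x)=\min_{\xi\neq0}\bigl(a_x(\xi)-\nu_{u(x)}(\xi)\bigr).
\]
Let $\xi_1,\xi_2$ be the basis of any apartment through $u(x)$. Since $a_x$ is a valuation on $W$, the minimum is attained at $\xi_1$ or $\xi_2$. The image of an edge lies in one apartment, so $m$ is concave and piecewise affine on each edge. Also, $m$ is $\Pi(X)$-invariant.

Let $\alpha=\eta$, or let $\alpha=\dH$ if no vertex is branched. We claim that for each vertex $i$ there is a form $\xi$ attaining the minimum $m(i)$ with
\begin{equation}\label{eq:harmonic}
\sum_{e\ni i}(\alpha_i\cdot C_e)\,\partial_e\nu_u(\xi)=0.
\end{equation}
If $\alpha=\eta$, then $\alpha_i\cdot C_e\neq0$ only when $u$ is constant on $e$, and any minimizing $\xi$ works. In the other case, \eqref{eq:polygon} shows that either no direction at $u_i$ is occupied, or exactly two directions $b,c$ are occupied and $h_b=h_c$. Choose an apartment through $u_i$ that enters the occupied directions, and take $\xi$ from its basis. Then $\nu(\xi)$ has slope $1$ in one of these directions and $-1$ in the other. So the sum is $\pm(h_b-h_c)=0$.

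For this $\xi$, we have $m\leq a(\xi)-\nu_u(\xi)$, with equality at $i$. Hence $\partial_ea(\xi)\geq\partial_em+\partial_e\nu_u(\xi)$. By \eqref{eq:slopes} and \eqref{eq:harmonic},
\[
-\alpha_i\cdot\dM\geq\sum_{e\ni i}(\alpha_i\cdot C_e)\,\partial_em.
\]
Sum over the vertices of $\Delta$. Since $\alpha$ is balanced, each edge appears twice with the same non-negative coefficient. The slopes of a concave function into an interval from its two ends have non-negative sum. Thus $-\alpha\cdot\dM\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Since $s$ is positive, $\dH\cdot\dM>0$ and $\dM^2\geq0$. By Lemma \ref{lem:degree}, some vertex is branched. In particular, the minimal energy is positive, so $\rho$ fixes no point of $T$ and is unbounded. Moreover, $\eta\cdot\dH>0$, $\eta^2=0$ and $\eta\cdot\dM\leq0$. By Lemma \ref{lem:index}, $\dM$ is a multiple of $\eta$ modulo the radical. The class $\eta$ does not depend on $\sigma$, so the same is true of $\dM'$. Therefore $M\cdot M'=\dM\cdot\dM'=0$.
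\end{proof}

\section{Abelian schemes and quaternion algebras}\label{sec:abelian}

From now on, $\rho:\Pi(X)\to\PGL_2(\bfC)$ is Zariski dense and not fibered. In particular, $\dim X\geq2$. In this section, we attach to $\rho$ a totally definite quaternion algebra and a collection of positive sections.

\subsection{The abelian scheme}

Lift the images of finitely many generators to $\SL_2(\bfC)$. By Cassels' theorem, there are an odd prime $\ell\neq p$ and an isomorphism $\bfC\cong\Ql$ that carries their entries into $\bfZ_\ell$. Fix this isomorphism. On a finite topological cover $X_1$ of $X$, the representation $\rho$ takes values in $U$. By Lemma \ref{lem:fibered}, the projectivization of $\rho^\bfC:\pi_1(X_1(\bfC))\to U$ does not factor through an orbicurve. So the following theorem applies.

\begin{thm}[{Corlette--Simpson \cite[Theorem 2]{CS08}}]\label{thm:CS}
Let $S$ be a complex projective manifold. Let $\varrho:\pi_1(S)\to\SL_2(\bfC)$ be a Zariski-dense representation whose projectivization does not factor through an orbicurve. Then there are a CM field $E$ and a polarized abelian scheme $A/S$ of relative dimension $[E:\bfQ]$, with an action of $\fo_E$, such that $\varrho$ is projectively equivalent to one of the rank two summands in
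\[
H_1(A/S,\bfC)=\bigoplus_{\tau:E\to\bfC}V_\tau.
\]
\end{thm}

Here $A$ is the pullback of the universal family on the polydisk Shimura stack of \cite{CS08}. We regard $A$ as an abelian scheme over $X_1$, and we let $V_{\tau_0}$ be the summand given by the theorem. The $V_\tau$ are Galois conjugate. Hence their projective monodromy representations are all Zariski dense, and they have the same kernel as $\rho^\bfC$.

Let $\dE=\bigoplus_\tau\dE_\tau$ be the de Rham homology of $A$, and let $d_\tau\in\{0,1,2\}$ be the rank of the Hodge subbundle $\Fil_\tau\subseteq\dE_\tau$. If $d_\tau=1$, then the line $\Fil_\tau$ defines an equivariant holomorphic period map $\varphi_\tau$ from the universal cover of $X_1(\bfC)$ to a disk in $\bfP^1(\bfC)$. It is not constant, by Zariski density. The line bundle
\[
\omega_\tau=\Hom(\dE_\tau/\Fil_\tau,\Fil_\tau)
\]
has as Chern form a positive multiple of the pullback of the Poincar\'e form by $\varphi_\tau$. So $\omega_\tau$ is nef and not numerically trivial.

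The characters $\det V_\tau$ have finite order \cite[Corollaire 4.2.8]{Del71}. Hence, on a finite \'etale cover of $X_1$, they are trivial and $V_{\tau_0}\cong\rho^\bfC$. By Gabber's lemma \cite{Del85}, an abelian scheme over a dense open subset of a noetherian scheme extends to a semi-abelian scheme after a proper surjective base change. So this cover has an alteration $X'$ with a semistable model $\fX/\fo_L$ over which $A$ extends to a semi-abelian scheme $\dA$. The action of $\fo_E$ extends to $\dA$ \cite[Proposition I.2.7]{FC90}. After an unramified extension of $L$, the smooth locus of the special fiber $X_0$ has a rational point $y$. Let $A_0=\dA_y$.

\begin{lem}\label{lem:frobenius}
The scheme $\dA$ is abelian. There is $\pi\in E$ such that, for each closed point $z\in X_0$ of degree $m$, the Frobenius endomorphism of $\dA_z$ is $\pi^m$.
\end{lem}

\begin{proof}
By Section \ref{sec:models}, $\rho$ defines a lisse $\Ql$-sheaf $\dF$ on $\fX$ that is constant on each component of $X_0$. Let $V$ be the $\tau_0$-component of $V_\ell(A)\otimes\Ql$ on $\fX_L$. The sheaves $V$ and $\dF$ are isomorphic and irreducible on $X'$. By Schur's lemma, $V\cong\dF\otimes\psi$ for a character $\psi$ of $\Gal(\Qp/L)$. Hence the Galois group of any closed point $x\in\fX_L$ acts on $V_x$ by scalars.

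Let $z$ be the specialization of $x$. Since $A_x$ has semistable reduction, inertia acts unipotently on $V_\ell(A_x)$, and its invariants are $V_\ell(\dA_z)$ \cite[Expos\'e IX]{SGA7}. So inertia is trivial on $V_x$, and the $\tau_0$-component of $V_\ell(\dA_z)$ has rank two. The rational character group of the toric part of $\dA_z$ is a vector space over $E$, and $\dim\dA_z=[E:\bfQ]$. Thus $\dA_z$ is an abelian variety or a torus. In the second case that component would have rank one. Every closed point of $X_0$ is a specialization, so $\dA$ is abelian.

Taking for $x$ a rational lift of $y$, we see that $\psi$ is unramified. Since $\fX$ is normal, the isomorphism $V\cong\dF\otimes\psi$ extends over $\fX$. So the Frobenius endomorphism $\pi_z$ acts on $V_z$ by the scalar $\psi(\mathrm{Frob})^m$. The algebra $E[\pi_z]\otimes_{E,\tau_0}\Ql$ acts faithfully on $V_z$. Hence $\pi_z\in E$ and $\pi_z=\pi_y^m$.
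\end{proof}

\subsection{The quaternion algebra}

Let $D=\End_E(A_0)\otimes\bfQ$. We use the theorem of Tate, Zarhin and Mori: for abelian varieties over a finitely generated field of characteristic $p$, the space $\Hom(A_1,A_2)\otimes\bfQ_\ell$ consists of all Galois-equivariant maps $V_\ell(A_1)\to V_\ell(A_2)$ \cite{Tat66,Zar14}. Since $\pi\in E$, it shows that $D$ is a quaternion algebra over $E$.

\begin{lem}\label{lem:isogeny}
There are a homomorphism $\rho_0:\Pi(X')\to D^\times$ and a $\rho_0$-equivariant, $E$-linear quasi-isogeny
\[
\phi:A_0\times\wt X_0\longrightarrow\dA|_{\wt X_0}.
\]
For every prime $\ell'\neq p$, the group $\rho_0(\Pi(X'))$ preserves a lattice in $V_{\ell'}(A_0)$, and the monodromy of $V_{\ell'}(A)$ on $X'$ is the continuous extension of $\rho_0$. The image of $\rho_0$ is relatively compact in $(D\otimes\bfR)^\times$.
\end{lem}

Here the denominator of $\phi$ is only required to be bounded on quasi-compact subsets.

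\begin{proof}
For a closed stratum $Y$ of $X_0$, let $I(Y)=\Hom_E(A_0\times Y,\dA|_Y)\otimes\bfQ$. By Lemma \ref{lem:frobenius} and the Chebotarev density theorem, $\pi_1^\et(Y)$ acts on both Tate modules through the same character with values in $(E\otimes\bfQ_\ell)^\times$. Since $Y$ is normal, homomorphisms extend from its generic point. Therefore $I(Y)\otimes\bfQ_\ell$ is the space of all $E\otimes\bfQ_\ell$-linear maps between the Tate modules. It follows that $I(Y)$ is a free $D$-module of rank one whose generators are quasi-isogenies. It also follows that restriction to a smaller stratum is bijective.

So the $I(Y)$ form a local system on $\Delta$. Let $\rho_0$ be its monodromy. On $\wt\Delta$, take the generator that is the identity at a chosen lift of $y$. It consists of quasi-isogenies over the components of $\wt X_0$ that agree on their intersections. Since $\wt X_0$ has strict normal crossings, they glue to give $\phi$.

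The scheme $\wt X_0$ is geometrically connected. So the pullbacks by $\phi$ of the lattice $T_{\ell'}(\dA)$ and of the polarization of $\dA$ are constant, and they are preserved by $\rho_0$. The isometries of a polarization form a compact real group. Finally, $\phi$ computes the monodromy of $V_{\ell'}(\dA)$ on the geometric special fiber. Since $\fX$ is proper, this determines its monodromy on $X'$.
\end{proof}

Taking $\ell'=\ell$, we see that $\rho_0$ has reduced norm one. We also see that $\rho|_{\Pi(X')}$ is conjugate to $\rho_0$ under $D\otimes_{E,\tau_0}\bfC\cong M_2(\bfC)$.

Let $K\subseteq\bfC$ be the field generated by the traces of $\rho(\Pi(X))$ in the adjoint representation. By Vinberg's theorem \cite{Vin71}, this field does not change on subgroups of finite index, and $\rho(\Pi(X))$ lies in a $K$-form of $\PGL_2$. So $\rho(\Pi(X))\subseteq B^\times/K^\times$ for a quaternion algebra $B/K$. By Lemma \ref{lem:alteration}, $\tau_0$ identifies $K$ with a subfield of $E$, and $B\otimes_KE\cong D$ compatibly with $\rho$ and $\rho_0$.

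\begin{prop}\label{prop:algebra}
The field $K$ is totally real, $B$ is totally definite, and $\rho$ is bounded at every prime of $K$ not above $p$. If $V_\tau$ and $V_{\tau'}$ are projectively equivalent, then $\tau|_K=\tau'|_K$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:isogeny}, $\rho$ is bounded at all places not above $p$, including the archimedean ones. A compact subgroup of $\PGL_2(\bfC)$ has real adjoint traces, and a compact subgroup of $\PGL_2(\bfR)$ is not Zariski dense. This proves the first assertion.

Let $K'\subseteq E$ be generated by the adjoint traces of $\pi_1(X'(\bfC))$ acting on the two-dimensional $E$-space $H_1(A,\bfQ)$. This group and $\rho_0(\Pi(X'))$ have the same $\ell$-adic closure. So $K'\otimes\bfQ_\ell=K\otimes\bfQ_\ell$ in $E\otimes\bfQ_\ell$, and $K'=K$. The second assertion follows.
\end{proof}

\subsection{Period maps}\label{sec:period}

For an embedding $\sigma:K\to\Qp$, let $P_\sigma$ be the $\bfP^1$-bundle on $X$ defined by $\rho$ and $B\otimes_{K,\sigma}\Qp\cong M_2(\Qp)$. Let
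\[
\Sigma=\{\tau|_K:d_\tau=1\},
\]
where $\tau$ is viewed as an embedding into $\Qp$.

Let $N$ be the rational covariant Dieudonn\'e module of $A_0$, and write $N\otimes\Qp=\bigoplus_\tau N_\tau$. The algebra $D$ acts on the isocrystal $N$. By Grothendieck--Messing theory, in the form of \cite[Proposition 5.15]{RZ96}, the quasi-isogeny $\phi$ induces a functorial isomorphism
\[
N\otimes\dO\cong\dE
\]
on the generic fiber of $\wt\fX$. By functoriality, it is $E$-linear and $\rho_0$-equivariant. Thus $\bfP(\dE_\tau)$ and $P_{\tau|_K}$ have the same pullback to $X'$.

If $d_\tau=1$, then $\Fil_\tau$ is a positive section over $X'$, and its line bundle $\omega_\tau$ comes from $X_1$. By Lemma \ref{lem:positive}, it descends to $X$ and depends only on $\sigma=\tau|_K$. So for each $\sigma\in\Sigma$ we get a positive section $s_\sigma$ of $P_\sigma$, or equivalently an equivariant analytic map
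\[
f_\sigma:\wt X\longrightarrow\bfP^1.
\]

\section{Non-archimedean uniformization and rigidity}\label{sec:rigidity}

In this section, we show that the maps $f_\sigma$ are the coordinates of a map to a product of Drinfeld upper half planes. We then prove the theorems of the introduction. We keep the notation of Section \ref{sec:abelian}. For a prime $\fp\mid p$ of $K$, let $\Sigma_\fp$ be the set of $\sigma\in\Sigma$ that induce $\fp$. For a prime $w\mid p$ of $E$, let $N_w$ be the corresponding summand of $N$.

\subsection{Counting period coordinates}

\begin{lem}\label{lem:bounded}
If $\Sigma_\fp$ is empty, then $\rho$ is bounded at $\fp$.
\end{lem}

\begin{proof}
Let $w\mid\fp$. Consider the Rapoport--Zink space of $p$-divisible groups with a quasi-isogeny from $A_0[w^\infty]$ \cite[Theorem 2.16]{RZ96}. After an unramified base change, the pair $(\dA[w^\infty],\phi)$ defines a $\rho_0$-equivariant map from $\wt\fX$ to this space. On generic fibers, its composite with the period morphism is given by the Hodge filtration. This composite is constant, because $d_\tau\in\{0,2\}$ for all $\tau$ inducing $w$. The period morphism is \'etale \cite[Proposition 5.17]{RZ96}, so it has discrete fibers. Hence the connected space $\wt{X'}$ maps to a single point. This point is fixed by $\rho_0$, and so is its specialization, which is a Dieudonn\'e lattice. Thus $\rho_0$ is bounded in $D_w^\times$.
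\end{proof}

The next lemma is the standard uniqueness argument for transversely projective structures; see \cite{LPT16} for this circle of ideas.

\begin{lem}\label{lem:schwarzian}
Suppose that $d_\tau=d_{\tau'}=1$ and $d\varphi_\tau\wedge d\varphi_{\tau'}=0$. Then $\tau|_K=\tau'|_K$.
\end{lem}

\begin{proof}
Write $\varphi=\varphi_\tau$. If $g$ is a meromorphic function on the universal cover of $X_1(\bfC)$ with $dg\wedge d\varphi=0$, then $\dot g=dg/d\varphi$ is another such function. Let $q$ be the Schwarzian derivative of $\varphi_{\tau'}$ with respect to $\varphi$. Then $q\,d\varphi^2$ is invariant under $\pi_1(X_1(\bfC))$. If $q=0$, then $\varphi_{\tau'}$ is a M\"obius transform of $\varphi$. So $V_\tau$ and $V_{\tau'}$ are projectively equivalent, and Proposition \ref{prop:algebra} applies.

Suppose that $q\neq0$. Near a general point, $q\,d\varphi^2=dz^2$ for a function $z$ that is unique up to $z\mapsto\pm z+c$. The Schwarzian derivative of $\varphi$ with respect to $z$ is
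\[
R=\frac{5\dot q^2-4q\ddot q}{8q^3}.
\]
It is invariant, so it is a rational function on $X_1$ with $dR\wedge d\varphi=0$.

If $R$ is constant, then $\varphi$ is a M\"obius transform of $z$ or of $e^{az}$. Hence $q\,d\varphi^2$ is the pullback of a non-zero rational quadratic differential on $\bfP^1$. The monodromy of $\varphi$ preserves its finite, non-empty set of poles. This contradicts Zariski density.

If $R$ is not constant, then resolve it and take the Stein factorization $X^\sharp\to C$. The map $\varphi$ is locally constant along a general fiber, so the monodromy group of that fiber fixes a point of $\bfP^1$. This group is normal in a Zariski-dense subgroup of $\PGL_2(\bfC)$. So it fixes infinitely many points, and it is trivial. Then $\rho^\bfC$ is trivial on the fiber, and $\rho$ is fibered by Lemma \ref{lem:fibered}. This is again a contradiction.
\end{proof}

\begin{prop}\label{prop:drinfeld}
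Suppose that $\Sigma_\fp$ is not empty. Then $\rho$ is unbounded at $\fp$, the algebra $B$ splits at $\fp$, and $\Sigma_\fp$ has a single element $\sigma$. Moreover, $f_\sigma$ takes values in $\bfP^1\smallsetminus\bfP^1(\sigma K_\fp)$.
\end{prop}

\begin{proof}
Let $\sigma=\tau|_K$ and $\sigma'=\tau'|_K$ lie in $\Sigma_\fp$, with $d_\tau=d_{\tau'}=1$. Let $w$ be the prime of $E$ induced by $\tau$, and let $F$ be a finite extension of $E_w$ that splits $D$. Then $\rho_0$ takes values in $\SL_2(F)$. Extend $\sigma$ and $\sigma'$ continuously to $K_\fp$, and then to $F$. We apply Proposition \ref{prop:key} to $\rho_0$ and to the pullbacks of $s_\sigma$ and $s_{\sigma'}$ to $X'$.

It shows that $\rho$ is unbounded at $\fp$, so $B$ splits at $\fp$. It also shows that $\omega_\tau\cdot\omega_{\tau'}\cdot H^{n-2}=0$ for an ample class $H$ on $X'$. This number is the integral of a non-negative form that vanishes exactly where $d\varphi_\tau\wedge d\varphi_{\tau'}$ does. Hence $d\varphi_\tau\wedge d\varphi_{\tau'}=0$, and $\sigma=\sigma'$ by Lemma \ref{lem:schwarzian}.

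Suppose that $f_\sigma$ takes a value in $\bfP^1(\sigma K_\fp)$. Then its pullback takes this value at a point $x$ of the generic fiber of $\wt\fX$ that is defined over a finite extension of $L$. So there is a rank one idempotent $\varepsilon\in B_\fp\cong M_2(K_\fp)$ with the following property. For every embedding $\mu$ of $E$ that induces $w$ and has $d_\mu=1$, the Hodge line at $x$ is $\varepsilon N_\mu$. Here we use that all such $\mu$ restrict to $\sigma$. For the other $\mu$ inducing $w$, the filtration of $N_\mu$ is trivial. Therefore
\[
N_w=\varepsilon N_w\oplus(1-\varepsilon)N_w
\]
is a decomposition of the filtered isocrystal of the $p$-divisible group $\dA_x[w^\infty]$. This filtered isocrystal is weakly admissible \cite{Fon79}, so each summand has equal Hodge and Newton numbers. The summands are isomorphic as isocrystals, since $\varepsilon$ and $1-\varepsilon$ are conjugate in $B_\fp$. But their Hodge numbers differ by the number of $\mu$ inducing $w$ with $d_\mu=1$, and $\tau$ is such an embedding. This is a contradiction.
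\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $K$ and $B$ be as in Proposition \ref{prop:algebra}. Let $\fs$ be the product of the primes $\fp\mid p$ with $\Sigma_\fp\neq\emptyset$, and let $i_\fp$ be the unique element of $\Sigma_\fp$. By Proposition \ref{prop:drinfeld}, $B$ splits and $\rho$ is unbounded at each $\fp\mid\fs$, and the maps $f_{i_\fp}$ define an equivariant map $\wt X\to\Omega_\fs$.

By Proposition \ref{prop:algebra} and Lemma \ref{lem:bounded}, $\rho$ is bounded at all other primes. Since $\Pi(X)$ is finitely generated, its action on $B$ by conjugation preserves an $\fo_K[1/\fs]$-lattice. The stabilizer $\Gamma\leq B^\times/K^\times$ of this lattice is $\fs$-arithmetic.

If $\omega(\fs)=0$, then $\Gamma$ is finite, which is impossible. If $\omega(\fs)=1$, then $\Gamma$ has a free subgroup $\Gamma_0$ of finite index. The cover of $X$ corresponding to $\rho^{-1}(\Gamma_0)$ then maps to the Mumford curve $\Gamma_0\backslash\Omega_\fs$, so $\rho$ is fibered. Hence $\omega(\fs)\geq2$.
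\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The group $\Gamma$ acts freely and cocompactly on $T_\fs$, so
\begin{equation}\label{eq:top}
H^r(\Gamma,\bfZ\Gamma)=H^r_c(T_\fs,\bfZ)\neq0.
\end{equation}
In particular, $\Gamma$ is not virtually free, and an injective $h$ satisfies the more general hypothesis.

Compose $h$ with an embedding $B^\times/K^\times\to\PGL_2(\bfC)$. The resulting representation is Zariski dense and not fibered. Its image has finite index in $\Gamma$. So its adjoint trace field is $K$, its quaternion algebra is $B$, and it is unbounded exactly at the primes dividing $\fs$. These are therefore the data produced in the proof of Theorem \ref{thm:A}. Hence $\fs$ is eligible over $p$, and there is an $h$-equivariant map $\wt X\to\Omega_\fs$. It descends to a morphism $X\to Y_\Gamma$ that induces $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorem \ref{thm:B}, there is a morphism $f:X\to Y=Y_\Gamma$ that induces an isomorphism $\Pi(X)\to\Gamma$. We claim that $f$ is surjective. If $r=2$ and $f$ is not surjective, then $f$ factors through a smooth curve or a point. Then $\Gamma$ embeds in a free group, which contradicts \eqref{eq:top}. If $X^\an$ is homotopy equivalent to $\Gamma\backslash T_\fs$, then $f^\an$ is a homotopy equivalence. By \eqref{eq:top}, the compact space $f(X)^\an$ has non-zero cohomology in degree $r$ with coefficients in some local system. Its topological dimension is at most $\dim f(X)$ \cite[Theorem 3.2.6]{Ber90}. So $\dim f(X)=r$, which proves the claim.

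Write $K_X=f^*K_Y+R$ with $R$ effective. Since $K_X$ and $f^*K_Y$ are nef,
\[
K_X^r\geq K_X^{r-1}\cdot f^*K_Y\geq\dots\geq(f^*K_Y)^r=\deg(f)\cdot2^r\,r!\,|\chi(\Gamma)|.
\]
This proves the inequality. If equality holds, then $f$ is birational. The divisor $R$ is then effective, exceptional and $f$-nef, so it is zero by the negativity lemma. Thus $f$ is \'etale of degree one, and $X\cong Y_\Gamma$. The converse is Proposition \ref{prop:unif}.
\end{proof}

\begin{thebibliography}{OSZP23}

\bibitem[Ber90]{Ber90} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Ber93]{Ber93} V.~G. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[Ber99]{Ber99} V.~G. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. \textbf{137} (1999).

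\bibitem[Car15a]{Car15a} D. Cartwright, \emph{Combinatorial tropical surfaces}, arXiv:1506.02023.

\bibitem[Car15b]{Car15b} D. Cartwright, \emph{Excluded homeomorphism types for dual complexes of surfaces}, arXiv:1506.04712.

\bibitem[Cas76]{Cas76} J.~W.~S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976).

\bibitem[CS08]{CS08} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. \textbf{144} (2008).

\bibitem[dJ95]{dJ95} A.~J. de Jong, \emph{\'Etale fundamental groups of non-Archimedean analytic spaces}, Compos. Math. \textbf{97} (1995).

\bibitem[dJ96]{dJ96} A.~J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

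\bibitem[Del85]{Del85} P. Deligne, \emph{Le lemme de Gabber}, Ast\'erisque \textbf{127} (1985).

\bibitem[Dri76]{Dri76} V.~G. Drinfeld, \emph{Coverings of $p$-adic symmetric regions}, Funct. Anal. Appl. \textbf{10} (1976).

\bibitem[FC90]{FC90} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fon79]{Fon79} J.-M. Fontaine, \emph{Modules galoisiens, modules filtr\'es et anneaux de Barsotti--Tate}, Ast\'erisque \textbf{65} (1979).

\bibitem[GS92]{GS92} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem[IN05]{IN05} H. Izeki and S. Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata \textbf{114} (2005).

\bibitem[JY85]{JY85} J. Jost and S.-T. Yau, \emph{A strong rigidity theorem for a certain class of compact complex analytic surfaces}, Math. Ann. \textbf{271} (1985).

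\bibitem[LPT16]{LPT16} F. Loray, J.~V. Pereira and F. Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. \textbf{3} (2016).

\bibitem[MV26]{MV26} J. Mendel and A. Vdovina, \emph{Non-archimedean uniformization of fake quadrics}, arXiv:2611.37261.

\bibitem[Mok85]{Mok85} N. Mok, \emph{The holomorphic or antiholomorphic character of harmonic maps into irreducible compact quotients of polydiscs}, Math. Ann. \textbf{272} (1985).

\bibitem[Mum79]{Mum79} D. Mumford, \emph{An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$}, Amer. J. Math. \textbf{101} (1979).

\bibitem[OSZP23]{OSZP23} A. Oswal, A.~N. Shankar, X. Zhu and A. Patel, \emph{$p$-adic hyperbolicity for moduli spaces of abelian motives}, arXiv:2310.06104.

\bibitem[RZ96]{RZ96} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.

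\bibitem[SGA7]{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem[Siu80]{Siu80} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. \textbf{112} (1980).

\bibitem[SV17]{SV17} J. Stix and A. Vdovina, \emph{Simply transitive quaternionic lattices of rank 2 over $\bfF_q(t)$ and a non-classical fake quadric}, Math. Proc. Cambridge Philos. Soc. \textbf{163} (2017).

\bibitem[Tat66]{Tat66} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966).

\bibitem[Var98]{Var98} Y. Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. \textbf{49} (1998).

\bibitem[Vin71]{Vin71} E.~B. Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Math. USSR-Izv. \textbf{5} (1971).

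\bibitem[Zar14]{Zar14} Yu.~G. Zarhin, \emph{Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. \textbf{12} (2014).

\end{thebibliography}

\end{document}
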